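\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OS}{\mathcal O_S}

\title[Groups without infinite characters]{Polycyclic and metabelian groups without infinite characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated solvable group of exponential growth need not have an infinite character. The examples are semi-direct products built from seven or more multiplicatively independent integers, or from a totally irreducible hyperbolic group of commuting toral automorphisms of rank at least seven. The result follows from a finiteness theorem for invariant Radon measures on the complement of a finite subset of a solenoid, in which nothing is assumed about entropy. The analogous groups in positive characteristic have infinite characters in every rank.
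\end{abstract}

\maketitle

\section{Introduction}

Guichardet determined the characters of the Baumslag--Solitar group $BS(1,2)$ in \cite{G}, and some of them are infinite: they are unbounded traces, defined on a proper ideal of the group $C^*$-algebra. Rosenberg proved in \cite{R} that $GL_n(K)$ has no such characters when $K$ is algebraic over a finite field, and asked what happens for other fields. Bekka, \cite{B}, and Boutonnet, \cite{Bo}, have since constructed infinite characters on $GL_n(\Q)$, on $SL_n(\Z)$ and on groups acting on trees. The monograph \cite{BH} gives an account of the subject.

A finitely generated virtually nilpotent group has only finite characters, because the primitive quotients of its $C^*$-algebra are simple, \cite{MR}; see also \cite{CM}. Moore and Rosenberg also showed in \cite{MR} that every other finitely generated solvable group has a primitive quotient which is not simple. Such a group has room for an infinite character, and the question is whether there always is one. As far as we know this has been open even for polycyclic and for metabelian groups. The answer turns out to be negative for both classes, and it depends on the characteristic of the underlying field.

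\begin{thm}\label{main}
\begin{enumerate}
\item[1)] Let $a_1,\dots,a_k\geq 2$ be multiplicatively independent integers and let $U\subseteq\Q^*$ be the group they generate. If $k\geq 7$, every character of $\Z[1/a_1\cdots a_k]\rtimes U$ is finite.
\item[2)] Let $U\subseteq GL_d(\Z)$ be free abelian of rank $k\geq 7$. Assume that $U$ contains a matrix all of whose positive powers have irreducible characteristic polynomial, and a matrix with no eigenvalue of modulus one. Then every character of $\Z^d\rtimes U$ is finite.
\item[3)] Let $f_1,\dots,f_k\in\mathbb F_p[t]$ be distinct monic irreducible polynomials and let $U\subseteq\mathbb F_p(t)^*$ be the group they generate. For every $k\geq1$ the group $\mathbb F_p[t,1/f_1\cdots f_k]\rtimes U$ has an infinite character.
\end{enumerate}
\end{thm}

In cases 1) and 2) the group $U$ acts on a solenoid or torus $X$, and the proper closed invariant subsets of $X$ are finite by the theorems of Furstenberg, \cite{F}, and Berend, \cite{Be}. An infinite character therefore gives an infinite invariant Radon measure on the complement of a finite set. Theorem \ref{radon} below says that there is no such measure. The invariant probability measures on $X$, which govern the finite characters, cf.\ \cite{LV}, are the subject of Furstenberg's conjecture and have been classified only under entropy assumptions, as in \cite{Ru}. We neither need nor obtain such a classification.

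To exclude an infinite Radon measure we exponentiate the negative definite function it defines. This produces invariant probability measures which converge to the Dirac measure at $0$, and the task is to show that they must then have a large atom at $0$. A point whose orbit is often close to $0$ has many good approximations by $S$-integers, and as in \cite{BCZ} this brings the Subspace Theorem into play. We have to sum over all dyadic scales, and for this the number of exceptional scales must be polynomial in the dimension. The bound of Evertse and Ferretti, \cite{EF}, is exponential in the dimension. In Section \ref{dioph} we prove the estimate we need by the method of Faltings and W\"ustholz, \cite{FW}, using Evertse's explicit form of the Product Theorem, \cite{E}. The induction over subvarieties in \cite{FW} is replaced by a single construction on an infinitesimal neighbourhood of a subvariety.

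The number seven comes from the exponent in this estimate. For $k=1$ there are infinite characters. We do not know what happens in cases 1) and 2) when $2\leq k\leq 6$. In particular the group $\Z[1/6]\rtimes\Z^2$, and the related question from \cite{DH} about atoms in limits of $\times2,\times3$-invariant measures, are out of our reach. The last section contains three examples, one of which proves 3).

\section{Characters and Radon measures on solenoids}\label{setting}

Let $\Gamma$ be a countable group. A factor representation $\pi$ of $\Gamma$ is \emph{traceable} when $\pi(\Gamma)''$ has a normal faithful semi-finite trace $\tau$ such that $0<\tau(\pi(x))<\infty$ for some positive $x\in C^*(\Gamma)$. The trace $\tau\circ\pi$ is then a \emph{character} of $\Gamma$. It is \emph{finite} when $\tau(1)<\infty$ and \emph{infinite} otherwise.

Let $K$ be a number field. For a place $v$ above $p\leq\infty$ we normalize $|\cdot|_v$ so that it restricts to $|\cdot|_p^{[K_v:\Q_p]/[K:\Q]}$ on $\Q$. The product formula then holds, and a sum of $N$ terms satisfies $|\sum_i x_i|_v\leq N^{d_v}\max_i|x_i|_v$, where $d_v=0$ for finite $v$ and $\sum_vd_v=1$. We write $h$ for the absolute logarithmic height. The height of a polynomial is the projective height of its vector of coefficients.

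Fix a finite set $S$ of $s$ places, containing the archimedean ones, and let $\OS$ be the ring of $S$-integers. Let $U\subseteq\OS^*$ be a subgroup of rank $k$, and let $R\subseteq\OS$ be a $U$-invariant additive subgroup of finite index. Then $R$ is a co-compact lattice in $\mathbb A=\prod_{v\in S}K_v$, and $U$ acts by multiplication on the compact group
$$
X=\mathbb A/R .
$$
Multiplication by a non-zero element of the ring $\Z[U]\subseteq K$ has finite kernel on $X$. An element $a\in U$ is \emph{hyperbolic} when $|a|_v\neq1$ for all $v\in S$.

\begin{thm}\label{radon}
Assume that $k\geq7$ and that $U$ contains a hyperbolic element. Let $F\subseteq X$ be a finite $U$-invariant set. Every $U$-invariant Radon measure on $X\setminus F$ is finite.
\end{thm}

The proof occupies Sections \ref{dioph} and \ref{measures}. Here we derive the consequence for characters. For $\Z[1/pq]\rtimes\Z^2$, the part of the argument which concerns ideals is due to Scarparo, \cite{Sc}.

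\begin{prop}\label{char}
Keep the assumptions of Theorem \ref{radon}, and assume that every proper closed $U$-invariant subset of $X$ is finite. Let $\Lambda$ be the dual group of $X$. Every character of $\Gamma=\Lambda\rtimes U$ is finite.
\end{prop}

\begin{proof}
We have $C^*(\Gamma)=C(X)\rtimes U$. Let $\pi$ be a traceable factor representation with trace $\tau$, and let $Y\subseteq X$ be the support of $\pi|_{C(X)}$. It is closed and invariant. If $Y$ is finite, a subgroup $U_0$ of finite index in $U$ fixes $Y$ point-wise. Then $\pi(\Lambda U_0)$ is abelian, so $\pi(\Gamma)$ is virtually abelian and $\pi(\Gamma)''$ is a matrix algebra. We may therefore assume that $Y=X$.

Each $u\neq1$ has only finitely many fixed points, so the action is topologically free. Since $U$ is amenable, every non-zero closed ideal of $C(X)\rtimes U$ intersects $C(X)$ non-trivially, \cite{AS}. Let $\mathfrak m$ be the non-zero ideal of elements $x$ for which $\pi(x)$ is of $\tau$-trace class. Then $\overline{\mathfrak m}\cap C(X)=C_0(V)$ for a non-empty open invariant set $V$, and $X\setminus V$ is finite.

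Let $f\in C_c(V)$ be non-negative. Choose a real $g\in C_c(V)$ with $gf=f$ and a self-adjoint $x\in\mathfrak m$ with $\|x-g\|\leq\frac12$. Then $f\leq 2f^{1/2}xf^{1/2}$, and hence $\tau(\pi(f))<\infty$. Thus $\tau\circ\pi$ is given on $C_c(V)$ by an invariant Radon measure $\nu$, which is finite by Theorem \ref{radon}. The projection
$$
e=\sup\{\pi(f):\ f\in C_c(V),\ 0\leq f\leq1\}
$$
is non-zero and commutes with $\pi(C(X))$ and $\pi(U)$, so $e=1$. Since $\tau$ is normal, $\tau(1)=\nu(V)<\infty$.
\end{proof}

\begin{proof}[Proof of 1) and 2) in Theorem \ref{main}]
In case 1) set $a=a_1\cdots a_k$ and $K=\Q$, and let $S$ consist of $\infty$ and the prime divisors of $a$. The dual of $\Z[1/a]$ is $X=\mathbb A/\Z[1/a]$, and $a$ is hyperbolic. The group $X$ is the inverse limit of the circle under multiplication by $a$, and a closed invariant set $Y\subseteq X$ is the inverse limit of its image in the circle. By \cite{F} this image is finite or the whole circle. Hence $Y$ is finite or $Y=X$.

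In case 2) the first of the two matrices generates a number field $K$ of degree $d$. It is its own commutant, so $U\subseteq\mathcal O_K^*$. The dual of $\Z^d$ has the form $\mathbb A/R$ with $S$ the set of archimedean places, and the second matrix is hyperbolic. Berend's theorem, \cite{Be}, says that a commutative semi-group of toral endomorphisms has no proper infinite closed invariant set, provided it has the following three properties. It contains a matrix all of whose positive powers have irreducible characteristic polynomial, each common eigenvector is expanded by some element, and it contains two multiplicatively independent elements. The group $U$ has these properties.

Proposition \ref{char} applies in both cases.
\end{proof}

\section{Diophantine inequalities at many scales}\label{dioph}

In this section $C$ denotes constants which depend only on $K$ and $S$.

\subsection{Slopes and heights}

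A \emph{weighted space} is a finite dimensional vector space $V$ of characteristic zero with a decreasing filtration $(F_v^t)_{t\in\mathbb R}$ for each $v\in S$. The filtration at $v$ is given by a basis whose elements carry integer weights, $F_v^t$ being the span of those with weight at least $t$. Subspaces, quotients, tensor products and symmetric powers inherit filtrations. The \emph{degree} of $V$ is the sum of all the weights at all $v\in S$, and the \emph{slope} of $V\neq0$ is its degree divided by $\dim V$. We use the Harder--Narasimhan filtration and the tensor product theorem from \cite[\S4]{FW}, see also \cite{T}, in the following form. Let $L\in\mathbb R$.

\begin{enumerate}
\item[(W1)] There is a subspace $W\subseteq V$ such that the non-zero quotients of $W$ have slope $\geq L$ and the non-zero subspaces of $V/W$ have slope $<L$. Every other subspace of the same dimension has smaller degree than $W$, also after extension of scalars.
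\item[(W2)] If the non-zero quotients of $V$ have slope $\geq L$, then those of $\operatorname{Sym}^DV$ have slope $\geq DL$, also after extension of scalars.
\end{enumerate}

An irreducible variety $Y\subseteq\mathbb P^n$ over $\Qb$ has a Faltings height $h(Y)\geq0$. There are constants $c_n$, bounded by a polynomial in $n$, with the following properties.

\begin{enumerate}
\item[(H1)] $h(\mathbb P^n)\leq c_n$.
\item[(H2)] Let $f$ be a form of degree $d$ which does not vanish on $Y$. Each component $Y'$ of $Y\cap\{f=0\}$ satisfies $\deg Y'\leq d\deg Y$ and $h(Y')\leq d\,h(Y)+(h(f)+c_nd)\deg Y$.
\item[(H3)] $Y$ is the common zero set of forms of degree $\leq(n+1)\deg Y$ and height $\leq h(Y)+c_n\deg Y$.
\item[(H4)] The points of height $\leq h(Y)+c_n\deg Y$ are Zariski dense in $Y$.
\end{enumerate}

Here (H2) is the arithmetic B\'ezout inequality, and (H3) comes from comparing $h(Y)$ with the height of the Chow form; see \cite{BGS} and \cite{Ph}. To obtain (H4), apply (H2) to $\dim Y$ general hyperplanes whose coefficients are roots of unity.

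We use Siegel's lemma in the version of Bombieri and Vaaler, \cite{BV}, combined with Hadamard's inequality.

\begin{enumerate}
\item[(S)] Let a subspace of $K^N$ be, over $\Qb$, the common kernel of linear forms of height $\leq H$. Then it has a basis whose heights have sum at most $N(H+\log N+C)$.
\end{enumerate}

For a polynomial in $m$ groups of variables and a multi-index $\alpha=(\alpha_1,\dots,\alpha_m)$, let $\partial^\alpha$ be the corresponding partial derivative divided by $\alpha!$. The last tool is the Product Theorem.

\begin{enumerate}
\item[(P)] Let $m\geq2$, $n_j\geq1$, $\bar n=n_1+\dots+n_m$ and $0<\eta\leq1$. Set $\Theta=(2m\bar n/\eta)^{c\bar n}$, where $c$ is a suitable absolute constant. Let $F\neq0$ be a form on $\prod_j\mathbb P^{n_j}$ over $\Qb$ of multi-degree $(e_1,\dots,e_m)$, with $e_j/e_{j+1}\geq\Theta$ for all $j<m$. Assume that $\partial^\beta F$ vanishes at $(z_1,\dots,z_m)$ whenever $\sum_j|\beta_j|/e_j\leq\eta$. Then $F$ vanishes on a product $\prod_jZ_j$ of irreducible varieties $Z_j\ni z_j$ such that
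$$
\deg Z_j\leq\Theta,\qquad e_j\,h(Z_j)\leq\Theta\,(e_1+\dots+e_m+h(F)).
$$
\end{enumerate}

This is contained in Theorems 1 and 2 of \cite{E}. Those theorems concern a common component of two loci on which the index of $F$ is at least $\sigma$ and $\sigma+\eta/(\bar n+1)$, respectively. To find one, choose nested components through $(z_j)$ of the loci with $\sigma=i\eta/(\bar n+1)$, $1\leq i\leq\bar n+1$. Two consecutive ones have the same dimension.

\subsection{The number of exceptional scales}

Let $n,M\geq2$ be integers and let $B\geq1$. A \emph{system of type $(n,M,B)$ and scale $L$} consists of the following data, for some $0\leq n'\leq n$.

\begin{enumerate}
\item[i)] For each $v\in S$, a basis $\ell_{v0},\dots,\ell_{vn'}$ of the space $V$ of linear forms in $X_0,\dots,X_{n'}$ over $\Q$, with integer coefficients of absolute value $\leq e^B$.
\item[ii)] Integer weights $c_{vi}\in[-ML,ML]$ for these bases, such that all non-zero quotients of $V$ have slope $\geq L$.
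\item[iii)] A non-zero $z\in\OS^{n'+1}$ such that $|\ell_{vi}(z)|_v\leq e^{B-c_{vi}}$ for all $v$ and $i$.
\end{enumerate}

\begin{thm}\label{scales}
The number of integers $j\geq0$ for which there is a system of type $(n,M,B)$ and scale $2^j$ is at most
$$
C\left(nM^2(n^2+M^2)\log(nM)+\log B\right).
$$
\end{thm}

The systems at different scales need not be related.

\begin{proof}
Set
$$
m=160s^3M^2,\quad\epsilon=\frac1{4sM},\quad J=\lceil4mn\log(2/\epsilon)\rceil,\quad\eta=\frac{\epsilon}{2J}.
$$
Let $\Delta=(mnM)^{Cmn}$, with $C$ so large that $\Delta$ exceeds $6s(2/\epsilon)^{mn}$, $10mn$, the constants $c_{n'}$ for $n'\leq n$, and the number $\Theta$ from (P) for $\bar n\leq mn$. Set $\Xi=\Delta^{2n+7}$ and $\kappa_i=\Xi^{i-2n}$ for $0\leq i\leq2n$.

We will show that there cannot be $2m$ systems whose scales are powers of $2$, are at least $\Delta B\,\Xi^{2n}$, and have successive ratios at least $2\Delta$. The number of scales is then at most $C((m+n^2)\log\Delta+\log B)$, as required. Assume for a contradiction that such systems are given. Each scale $L$ satisfies
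\begin{equation}\label{large}
\kappa_0L\geq\Delta B\geq(s+1)B+\log(2n+2).
\end{equation}
If $n'=0$, then ii), iii) and the inequality $\prod_{v\in S}|z|_v\geq1$ give $L\leq2sB$. So $n'\geq1$ in all the systems.

\smallskip
\emph{Step 1: subvarieties of small height.} Consider one of the systems. Let $\mathcal P_i$ be the set of non-zero forms over $\Qb$ of degree $\leq\Delta^2$ and height $\leq\kappa_iL$ which vanish at $z$. Put $Y^0=\mathbb P^{n'}$ and define $Y^i$ for $1\leq i\leq2n$ as follows. If all of $\mathcal P_i$ vanishes on $Y^{i-1}$, put $Y^i=Y^{i-1}$ and call $i$ \emph{idle}. Otherwise choose $f\in\mathcal P_i$ which does not vanish on $Y^{i-1}$, and let $Y^i$ be a component of $Y^{i-1}\cap\{f=0\}$ through $z$.

At most $n$ indices fail to be idle. Hence some $i$ is idle for at least $m$ of the $2m$ systems. We keep $m$ such systems, with scales $L_1<\dots<L_m$, dimensions $n_j$ and points $z_j$. Set $\kappa=\kappa_{i-1}\leq\Xi^{-1}$.

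By (H1), (H2) and \eqref{large}, the variety $Y^{i-1}$ of the $j$th system has degree at most $\Delta^{2n}$ and height at most $(2n+1)\Delta^{2n}\kappa L_j$. Let $Y_j$ be the union of its conjugates over $K$. Then $z_j\in Y_j$. By (H4), and because $\mathcal P_i$ is invariant under conjugation over $K$, we have:
\begin{enumerate}
\item[a)] The points of height $\leq\Delta^{2n+1}\kappa L_j$ are Zariski dense in $Y_j$.
\item[b)] Every form of degree $\leq\Delta^2$ and height $\leq\Xi\kappa L_j$ which vanishes at $z_j$ vanishes on $Y_j$.
\end{enumerate}

\smallskip
\emph{Step 2: two quotients.} Let $T$ be a large multiple of $8sMJL_m$ and set $D_j=T/L_j$. Let $E_j$ be the space of forms over $K$ of degree $D_j$ in the variables of the $j$th system. For an integer $0\leq t\leq D_j$, let $G_j(t)\subseteq E_j$ consist of the forms whose derivatives of order $\leq t$ vanish on $Y_j$. Already the point $z_j$ imposes $\binom{t+n_j}{n_j}$ conditions, so
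\begin{equation}\label{dim}
\dim E_j/G_j(t)\geq\binom{t+n_j}{n_j}\geq(t/D_j)^{n}\dim E_j .
\end{equation}
Let $t$ run from $\epsilon D_j/2$ to $\epsilon D_j$ in $J$ steps of length $\eta D_j$. By \eqref{dim} the dimension of $E_j/G_j(t)$ grows in total by a factor at most $(2/\epsilon)^n$. So there is a step, from $t_j$ to $t_j'=t_j+\eta D_j$, in which it grows by a factor at most $e^{1/4m}$. Set
$$
E=\bigotimes_jE_j,\qquad Q=\bigotimes_jE_j/G_j(t_j'),\qquad Q'=\bigotimes_jE_j/G_j(t_j),
$$
and $q=\dim Q$. Then $Q'$ is a quotient of $Q$, and
\begin{equation}\label{QQ}
\dim Q'\geq\tfrac34q,\qquad q\geq(\epsilon/2)^{mn}\dim E .
\end{equation}
Over $\Qb$ the dual of $Q$ is spanned by the functionals
\begin{equation}\label{func}
P\mapsto\partial^\alpha P(y_1,\dots,y_m),\qquad|\alpha_j|\leq t_j',\quad y_j\in Y_j,
\end{equation}
and it suffices to use points $y_j$ as in a). The same holds for $Q'$, with $t_j$ in place of $t_j'$.

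\smallskip
\emph{Step 3: the auxiliary polynomial.} For each $v\in S$ the monomials in the forms $\ell_{vi}$ of the $m$ systems constitute a basis of $E$, which we call the $v$-monomials. The weights of $E_j/G_j(t_j')$ lie in $[-MT,MT]$, and its slope is at least $D_jL_j=T$ by (W2). Let $\mu_v$ be the mean of the weights of $Q$ at $v$ and set $\theta_v=\mu_v-mT/4s$. Then
\begin{equation}\label{theta}
\sum_{v\in S}\theta_v\geq\tfrac34mT .
\end{equation}
The weight at $v$ of a random basis vector of $Q$ is a sum of $m$ independent variables, each bounded by $MT$. By Chebyshev's inequality it is less than $\theta_v$ with probability at most $16s^2M^2/m=1/(10s)$. Let $E^v\subseteq E$ be the span of the $v$-monomials of weight $\geq\theta_v$. It follows that the images of the spaces $E^v$ in $Q$ intersect in a subspace of dimension at least $\frac9{10}q$. By \eqref{QQ} the image of this subspace in $Q'$ has dimension at least $q/2$.

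Let $\mathcal S$ be the space of tuples $(P_v)\in\prod_{v\in S}E^v$ whose entries all have the same image in $Q$. Taking as coordinates the coefficients of each $P_v$ with respect to the $v$-monomials, we regard $\mathcal S$ as a subspace of $K^{N}$, where $N\leq s\dim E$. The natural map $\mathcal S\to Q'$ has rank at least $q/2$.

A derivative $\partial^\alpha$ of a $v$-monomial has integer coefficients, and the sum of their absolute values is at most $\prod_j((2n+2)e^B)^{D_j}$. By \eqref{func}, a) and \eqref{large}, the space $\mathcal S$ is therefore defined by linear equations of height at most
$$
\sum_jD_j\left(\Delta^{2n+1}\kappa L_j+B+\log(2n+2)\right)\leq\Delta^{2n+2}\kappa T .
$$
Since $N$ is bounded by a polynomial in $T$, we may assume that $\log N+C\leq\kappa T$. At least $q/2$ vectors of the basis provided by (S) have non-zero image in $Q'$. By \eqref{QQ} one of them, $\mathbf P=(P_v)$, has $h(\mathbf P)\leq\Delta^{2n+3}\kappa T$. Using \eqref{large} again we find that
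\begin{equation}\label{small}
H:=h(\mathbf P)+\log N+\sum_jD_j\big((s+1)B+\log(2n+2)\big)\leq\Delta^{2n+4}\kappa T .
\end{equation}
In particular $H<T$.

\smallskip
\emph{Step 4: vanishing.} Let $\mathbf z=(z_1,\dots,z_m)$ and let $|\alpha_j|\leq t_j'$ for all $j$. The number $\xi=\partial^\alpha P_v(\mathbf z)\in K$ does not depend on $v$, since $z_j\in Y_j$. We claim that $\xi=0$.

Write $|\mathbf P|_w$ for the largest $w$-adic absolute value of a coordinate of $\mathbf P$. For $w\notin S$ we have $|\xi|_w\leq|\mathbf P|_w$. For $v\in S$ we estimate $\xi$ using $P_v$. The derivative of a $v$-monomial is a sum of terms in which $|\alpha_j|\leq\epsilon D_j$ of the linear factors from the $j$th system have been removed, for each $j$. The remaining factors have total weight at least $\theta_v-m\epsilon MT$. By iii),
$$
|\xi|_v\leq|\mathbf P|_v\Big(N\prod_j((2n+2)e^B)^{D_j}\Big)^{d_v}\exp\Big(B\sum_jD_j-\theta_v+m\epsilon MT\Big).
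$$
Together with \eqref{theta} and \eqref{small} this gives
$$
\prod_w|\xi|_w\leq\exp\left(H-\tfrac34mT+\tfrac14mT\right)<1 .
$$
So $\xi=0$ by the product formula.

\smallskip
\emph{Step 5: the contradiction.} Fix $v\in S$. Since $P_v$ has non-zero image in $Q'$, there is an $\alpha$ with $|\alpha_j|\leq t_j$ such that $F=\partial^\alpha P_v$ does not vanish on $\prod_jY_j$. The form $F$ has height at most $H$, and its degrees $e_j$ lie in $[D_j/2,D_j]$. Hence $e_j/e_{j+1}\geq\Delta$. If $\sum_j|\beta_j|/e_j\leq\eta$, then $|\alpha_j|+|\beta_j|\leq t_j'$, and $\partial^\beta F(\mathbf z)=0$ by Step 4.

By (P), $F$ vanishes on a product $\prod_jZ_j$ with $z_j\in Z_j$, $\deg Z_j\leq\Delta$ and
$$
h(Z_j)\leq\frac{2\Delta L_j}{T}\Big(\sum_iD_i+H\Big)\leq\Delta^{2n+6}\kappa L_j .
$$
By (H3), $Z_j$ is the zero set of forms of degree $\leq\Delta^2$ and height $\leq\Delta^{2n+7}\kappa L_j=\Xi\kappa L_j$. They vanish at $z_j$, and so $Y_j\subseteq Z_j$ by b). Thus $F$ vanishes on $\prod_jY_j$, a contradiction.
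\end{proof}

\subsection{Points with many approximations}

For an integer $M\geq2$ set
$$
N(M)=\lceil s^2M(2+\log(sM))\rceil+1 .
$$
Call a vector $b\in\Z^S$ \emph{$(M,L)$-admissible} when $|b_v|\leq ML$ for all $v$ and $\sum_vb_v\geq2L$.

\begin{lemma}\label{comb}
Let $\Omega$ be a set of $N(M)$ points in a vector space over $\Q$, and let an $(M,L)$-admissible vector $b(p)$ be given for each $p\in\Omega$. For $P\subseteq\Omega$ let $V_P$ be the span of the differences of the points in $P$. Filter it by letting $F_v^t$ be the span of the differences of the points $p\in P$ with $b_v(p)\geq t$. Then some non-zero $V_P$ has slope at least $L$.
\end{lemma}

\begin{proof}
Write $r(P)=\dim V_P$. Assume first that $r(\Omega)\geq sM$, and let $P$ consist of $sM+1$ affinely independent points. The weights of $V_P$ at $v$ are the numbers $b_v(p)$, $p\in P$, with one largest number omitted. So $V_P$ has degree at least $2L(sM+1)-sML$, and slope at least $L$.

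Assume next that $r(\Omega)<sM$. Set $g(r)=s(1+\sum_{i=1}^r1/i)$, and call $P$ \emph{dense} when $r(P)\geq1$ and $\#P-1\geq r(P)g(r(P))$. By the choice of $N(M)$ the set $\Omega$ is dense. Let $P$ be a dense set for which $r=r(P)$ is minimal, and note that $\#P>s$. If $P'\subseteq P$ is non-empty and $r(P')<r$, then $P'$ is not dense. Since $g(r-1)=g(r)-s/r$, it follows that
\begin{equation}\label{dense}
\#P'-1\leq r(P')\,g(r-1)\leq r(P')\,\frac{\#P-s}{r}.
\end{equation}
Remove $s$ points from $P$, among them a point maximizing $b_v$ for each $v$, and call the remaining set $P_0$. Fix $v$ and $t$ and let $P'=\{p\in P:\ b_v(p)\geq t\}$. We claim that
$$
\frac{\dim F_v^t}{r}\geq\frac{\#(P'\cap P_0)}{\#P_0}.
$$
This is clear if $P'$ is empty or $r(P')=r$. Otherwise $P'$ contains one of the removed points, and the claim follows from \eqref{dense}. Consequently the mean weight of $V_P$ at $v$ is at least the mean of $b_v$ over $P_0$. Summing over $v$ shows that $V_P$ has slope at least $2L$.
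\end{proof}

Call an integer $j\geq0$ \emph{$M$-exceptional} when there are $x\in\mathbb A$, distinct elements $z_1,\dots,z_{N(M)}$ of $\OS$ and $(M,2^j)$-admissible vectors $b(i)$ such that
$$
|x_v-z_i|_v\leq e^{-b_v(i)}\qquad\text{for all $i$ and all $v\in S$.}
$$

\begin{cor}\label{exc}
At most $CM^5(\log M)^4$ integers are $M$-exceptional.
\end{cor}

\begin{proof}
Let $j$ be $M$-exceptional and set $L=2^j$, $N=N(M)$. Let $V$ be the space of linear forms $\sum_i\gamma_iZ_i$ over $\Q$ with $\sum_i\gamma_i=0$. Let $F_v^t$ consist of the forms which involve only variables $Z_i$ with $b_v(i)\geq t$. Take $W\subseteq V$ as in (W1).

Then $W$ contains a difference $Z_i-Z_{i'}$ with $i\neq i'$. Otherwise the $Z_i$ would be distinct modulo $W$, and Lemma \ref{comb} would give a subspace of $V/W$ of slope at least $L$. Note here that the filtrations induced on $V_P$ by those of $V/W$ contain the ones used in the lemma.

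Next we bound the height of $W$. After reordering the variables, $W$ is the row space of a rational matrix $(I\,|\,A)$. Consider a subspace $W'$ over $\Qb$ given by a matrix $(I\,|\,A')$ of the same size, and impose the conditions
$$
W'\subseteq V,\qquad\dim(W'\cap F_v^t)\geq\dim(W\cap F_v^t)\quad\text{for all }v,t.
$$
They are expressed by the vanishing of minors, which are polynomials in the entries of $A'$ of degree $\leq N$ with integer coefficients bounded by $N!$. By (W1) the only solution is $A'=A$. Starting from a projective space of dimension $\leq N^2$, we can thus cut down to the point $(1:A)$ by at most $N^2$ of these equations, passing each time to a component through the point. By (H1), (H2) and (H4), $h(1:A)\leq\exp(CN^2\log N)$.

Clearing denominators gives a basis $X_0,\dots,X_{n'}$ of $W$ consisting of forms with integer coefficients. For each $v$, Cramer's rule gives a basis $\ell_{v0},\dots,\ell_{vn'}$ of $W$ which is adapted to the filtration at $v$ and consists of integer combinations of the $X_i$. The logarithms of all these coefficients are bounded by $\exp(CN^2\log N)$. If $\ell=\sum_i\gamma_iZ_i\in F_v^t$ has integer coefficients, then
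$$
|\ell(z_1,\dots,z_N)|_v=\Big|\sum_i\gamma_i(z_i-x_v)\Big|_v\leq N\max_i|\gamma_i|\,e^{-t}.
$$
The values of $X_0,\dots,X_{n'}$ at $(z_1,\dots,z_N)$ lie in $\OS$, and they are not all zero because $z_i\neq z_{i'}$. We have obtained a system of type $(N,M,B)$ and scale $2^j$ with $\log B\leq CN^2\log N$. Now apply Theorem \ref{scales}.
\end{proof}

\section{Finiteness of invariant Radon measures}\label{measures}

We now assume the hypotheses of Theorem \ref{radon} and fix a hyperbolic element $a\in U$. Constants may depend on $K$, $S$, $U$ and $a$. Set $|y|=\max_v|y_v|_v$ for $y\in\mathbb A$, and
$$
O_r=\{y\in\mathbb A:\ |y|\leq r\},\qquad O=O_{1/3}.
$$
If a difference of two points of $O$ is an $S$-integer $z$, then $\prod_{v\in S}|z|_v\leq2\cdot3^{-s}<1$, so $z=0$. We can therefore regard $O$ as a neighbourhood of $0$ in $X$.

The map $u\mapsto(\log|u|_v)_{v\in S}$ has finite kernel on $U$, and its image is a discrete subgroup of rank $k$ in the hyperplane where the coordinates have sum zero. Hence the set
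$$
\Phi_t=\{u\in U:\ |\log|u|_v|\leq t\ \text{for all }v\in S\}
$$
has between $C^{-1}t^k$ and $Ct^k$ elements when $t\geq1$.

\subsection{Probability measures near the fixed point}

\begin{prop}\label{prob}
We have $\lim_{r\to0}\sup_\mu\mu(O_r\setminus\{0\})=0$, where the supremum is over all $U$-invariant Borel probability measures on $X$.
\end{prop}

\begin{proof}
Let $\mu$ be such a measure. For $v\in S$ the subspace $\{y\in\mathbb A:\ y_v=0\}$ is $\sigma$-compact and maps injectively into $X$. On the part of its image where $y_w\neq0$, the Borel function $\log|y_w|_w$ is shifted by the non-zero constant $\log|a|_w$ under $a$. That part is therefore $\mu$-null. So in $O\setminus\{0\}$ we need only consider points with all coordinates non-zero.

For $y\in\mathbb A$ with all coordinates non-zero, the set $U(y)=\{u\in U:\ uy\in O\}$ is finite. When it is non-empty, put
$$
\beta_v(y)=\max_{u\in U(y)}\log|u|_v,\qquad\lambda(y)=\sum_{v\in S}\beta_v(y).
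$$
By the product formula $\lambda(uy)=\lambda(y)$ for $u\in U$, and
\begin{equation}\label{cluster}
0\leq\beta_v(y)-\log|u|_v\leq\lambda(y)\qquad\text{for }u\in U(y).
\end{equation}
Let $A_j\subseteq X$ be the set of such points $y\in O$ with $2^{j+2}\leq\lambda(y)<2^{j+3}$, and set $\delta_j=\sup_\mu\mu(A_j)$. If $y\in O_r$, then $a^i\in U(y)$ for all $0\leq i\leq i(r)$, where $i(r)\to\infty$ as $r\to0$. It follows that $\lambda(y)\geq i(r)h(a)$. Since $h(a)>0$, it suffices to prove that $\sum_j\delta_j<\infty$.

Let $M\geq32$, and let $L=2^j\geq s$, where $j$ is not $M$-exceptional. Fix $x\in\mathbb A$. If $u\in\Phi_{ML/2}$ and the image of $ux$ lies in $A_j$, there is a $z\in R$ such that $u\in U(x-z)$ and $4L\leq\lambda(x-z)<8L$. Let $b_v$ be the integer part of $\beta_v(x-z)$. By \eqref{cluster},
$$
|b_v|\leq ML/2+8L+1\leq ML,\qquad\sum_vb_v\geq4L-s\geq2L .
$$
Moreover $|x_v-z|_v\leq e^{-b_v}$ by the definition of $\beta_v$. Since $j$ is not $M$-exceptional, fewer than $N(M)$ elements $z$ occur in this way. By \eqref{cluster} each of the sets $U(x-z)$ is contained in a translate of $\Phi_{8L}$. Thus at most $CN(M)L^k$ elements $u\in\Phi_{ML/2}$ move the image of $x$ into $A_j$. Integration with respect to an invariant measure gives
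$$
\delta_j\leq C\,\frac{N(M)L^k}{(ML)^k}\leq CM^{1-k}\log M .
$$
Take $M=2^i$ with $i\geq5$. By Corollary \ref{exc}, the inequality $\delta_j>Ci\,2^{(1-k)i}$ holds for at most $Ci^42^{5i}$ values of $j$. Since $\delta_j\leq1$ and $k\geq7$, we conclude that
\[
\sum_j\delta_j\leq C+C\sum_{i\geq5}i^5\,2^{(6-k)i}<\infty .\qedhere
\]
\end{proof}

\subsection{Radon measures}

Let $\Lambda$ be the dual group of $X$. A function $\psi:\Lambda\to[0,\infty)$ with $\psi(0)=0$ is \emph{negative definite} when $e^{-t\psi}$ is positive definite for all $t>0$.

\begin{lemma}\label{bounded}
Every $U$-invariant negative definite function $\psi$ on $\Lambda$ is bounded.
\end{lemma}

\begin{proof}
By Bochner's theorem $e^{-t\psi}$ is the Fourier transform of a probability measure $\mu_t$ on $X$, and $\mu_t$ is $U$-invariant. As $t\to0$ these measures converge weakly to the Dirac measure at $0$, so $\mu_t(O_r)\to1$ for every $r>0$. By Proposition \ref{prob} there is a $t>0$ with $\mu_t(\{0\})\geq\frac34$. Then $e^{-t\psi}\geq\frac12$ on all of $\Lambda$.
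\end{proof}

\begin{proof}[Proof of Theorem \ref{radon}]
Consider first an invariant Radon measure $\nu$ on $X\setminus\{0\}$. Let $\omega=\max_v\max\{|a|_v,|a|_v^{-1}\}$, and let $\Omega=\{y\in O:\ |y|\geq1/(3\omega)\}$. This is a compact subset of $X\setminus\{0\}$.

Let $i\geq0$ and let $y\in O$ satisfy $e^{-i-1}<|y|\leq e^{-i}$. One of $a$ and $a^{-1}$ expands the largest coordinate of $y$, and neither increases $|\cdot|$ by more than the factor $\omega$. Repeated multiplication by this element therefore takes $y$ into $\Omega$ in at most $C(i+1)$ steps. By invariance,
\begin{equation}\label{shell}
\nu\left(\{y\in O:\ e^{-i-1}<|y|\leq e^{-i}\}\right)\leq C(i+1)\,\nu(\Omega).
\end{equation}
For each $\chi\in\Lambda$ the function $1-\operatorname{Re}\chi(y)$ is bounded on $O$ by a constant times $|y|$. Since also $\nu(X\setminus O)<\infty$, it follows from \eqref{shell} that
$$
\psi(\chi)=\int_{X\setminus\{0\}}(1-\operatorname{Re}\chi(x))\,d\nu(x)
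$$
is finite. By Schoenberg's theorem $\psi$ is negative definite. It is $U$-invariant, and hence bounded by Lemma \ref{bounded}.

For $x\neq0$ the averages of $\chi(x)$ over a F{\o}lner sequence in $\Lambda$ tend to $0$. By dominated convergence every compact subset of $X\setminus\{0\}$ has measure at most $\sup\psi$. So $\nu$ is finite.

Now let $\nu$ be an invariant Radon measure on $X\setminus F$. Choose $i\geq1$ such that $a^i$ fixes $F$ point-wise, and let $\varphi:X\to X$ be multiplication by $a^i-1$. Then $\varphi$ commutes with $U$, and its kernel is finite and contains $F$. The formula $\nu'(A)=\nu(\varphi^{-1}(A))$ defines an invariant Radon measure on $X\setminus\{0\}$. By the first part $\nu(X\setminus\ker\varphi)<\infty$, and the finite set $\ker\varphi\setminus F$ also has finite measure.
\end{proof}

\section{Examples}

The first example exhibits concrete groups to which the results apply. The other two show that infinite characters appear in rank one and in positive characteristic.

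\begin{example}
Let $p_1,\dots,p_7$ be distinct primes. The group
$$
\left\langle x,t_1,\dots,t_7\ \middle|\ t_it_j=t_jt_i,\ t_ixt_i^{-1}=x^{p_i}\right\rangle
$$
is isomorphic to $\Z[1/p_1\cdots p_7]\rtimes\Z^7$. It is finitely presented, metabelian and of exponential growth, and all its characters are finite.

For a polycyclic example, let $K$ be a totally real field of degree $d\geq8$ and let $U$ be a torsion-free subgroup of finite index in $\mathcal O_K^*$. It has rank $d-1$, and every $u\neq1$ in $U$ is hyperbolic. The unit groups of the finitely many proper subfields have smaller rank, so some $u\in U$ has no positive power in a proper subfield. By 2) of Theorem \ref{main}, the group $\mathcal O_K\rtimes U\cong\Z^d\rtimes\Z^{d-1}$ has no infinite character.
\end{example}

\begin{example}
Let $R=\OS$ and let $U$ be generated by a single hyperbolic element $a$. Define $y\in\mathbb A$ by $y_v=1$ when $|a|_v<1$ and $y_v=0$ otherwise. Both cases occur by the product formula, so $y\notin R$. In $\mathbb A$ we have $a^iy\to0$ as $i\to\infty$ and $a^i(y-1)\to0$ as $i\to-\infty$. Thus the orbit of $y$ is an infinite closed discrete subset of $X\setminus\{0\}$, and counting measure on it is an infinite invariant Radon measure. The representation of $C(X)\rtimes U$ on $\ell^2$ of the orbit is irreducible and its image contains the compact operators, so it gives an infinite character. This mechanism is classical, cf.\ \cite{G} and \cite{BH}.
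\end{example}

\begin{example}
We prove 3) of Theorem \ref{main}. The construction rests on the sparseness of Pascal's triangle modulo $p$, which is also behind Ledrappier's example, \cite{L}. Set $f=f_1\cdots f_k$, $\delta=\deg f$ and $\Lambda=\mathbb F_p[t,1/f]$. The dual group is $X=\operatorname{Hom}(\Lambda,\mathbb F_p)$, and we let $(u\xi)(g)=\xi(ug)$. Define $x\in X$ by letting $x(g)$ be the coefficient of $t^{-1}$ in the expansion of $g$ in $\mathbb F_p((t^{-1}))$. Then $x(t^{\delta-1}/f)=1$, so $x\neq0$. Let $Y$ be the closure of the orbit of $x$.

Fix a power $q$ of $p$ with $q>2\delta+2$. Let $g=P/f^c\in\Lambda$, with $P$ a polynomial and $c\geq0$, and choose $i_0$ such that $q^{i_0}>\max\{c,\deg P\}$. Consider $u=\prod_lf_l^{e_l}$, and assume that for some $i\geq i_0$ the $i$th digit of every $e_l$ in base $q$ is $1$. That is, $e_l=r_l+q^i+q^{i+1}e_l'$ with $0\leq r_l<q^i$ and $e_l'\in\Z$. Then
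$$
ug=P_1\cdot\Big(\prod_lf_l^{e_l'}\Big)^{q^{i+1}},\qquad P_1=Pf^{q^i-c}\prod_lf_l^{r_l},
$$
and $P_1$ is a polynomial of degree less than $(2\delta+1)q^i\leq q^{i+1}-2$. In the expansion of the second factor all exponents are multiples of $q^{i+1}$. Hence $x(ug)=0$.

It follows that in any cube of side $q^{i_0+n}$ in $U\cong\Z^k$, the proportion of elements $u$ with $x(ug)\neq0$ is at most $(1-q^{-k})^n$. The same bound then holds for every $\xi\in Y$ in place of $x$. So an invariant probability measure on $Y$ gives measure zero to $\{\xi:\ \xi(g)\neq0\}$ for every $g$, and is therefore the Dirac measure at $0$. In particular $Y\setminus\{0\}$ contains no finite orbit. The fixed points of an element $u\neq1$ form a finite invariant set, so $U$ acts freely on $Y\setminus\{0\}$.

The elements $1,t,\dots,t^{\delta-1}$ generate $\Lambda$ as a module over $\mathbb F_p[U]$. Hence the translates of the compact open set
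$$
\Omega=\{\xi\in Y:\ \xi(t^i)\neq0\ \text{for some}\ 0\leq i<\delta\}
$$
cover $Y\setminus\{0\}$. A co-compact action of an abelian group on a locally compact Hausdorff space has a non-zero invariant Radon measure, \cite{KMR}. The invariant Radon measures $\nu$ on $Y\setminus\{0\}$ with $\nu(\Omega)=1$ thus form a non-empty, vaguely compact convex set. Let $\nu$ be an extreme point. It is ergodic, and it is infinite because there is no invariant probability measure on $Y\setminus\{0\}$.

Consequently $L^\infty(Y,\nu)\rtimes U$ is an infinite semi-finite factor, generated by a representation of $\Lambda\rtimes U$. The indicator function of $\Omega$ is the restriction of a non-negative continuous function on $X$, and it has trace $1$. The representation is therefore traceable, and its character is infinite.
\end{example}

\end{document}
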